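# Almost global existence for three-dimensional capillary water waves with a compact free surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional irrotational free-boundary Euler equations with surface tension. We prove that Gevrey data of size $\varepsilon$, of any Gevrey index, give solutions that exist and stay small for times $\varepsilon^{-N}$, for every $N$. This holds for a nearly spherical drop, which has exact resonances and no free parameter. It also holds for doubly periodic gravity–capillary waves, for every lattice, every depth and almost every value of gravity. No symmetry is assumed.

## 1. Introduction

### 1.1 The equations

The density and the surface tension equal $1$. We treat two problems.

- **(D) The drop.** Here $\Sigma=\mathbb S^2$ and the fluid occupies $\{\tau x:x\in\Sigma,\ 0\le\tau<\rho(t,x)\}$. Put $\zeta=\rho-1$, $\eta=(\rho^3-1)/3$ and $g=0$.
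- **(P) Periodic waves.** Here $\Sigma=\mathbb R^2/\Gamma$ is any flat torus and the fluid occupies $\{-h<y<\eta(t,x)\}$, with depth $0<h\le\infty$ and gravity $g>0$. Put $\rho=1$ and $\zeta=\eta$.

Let $\psi$ be the trace of the velocity potential on the free surface, and let $\kappa$ be the sum of the principal curvatures. Let $G=G(\eta)$ be the symmetric Dirichlet–Neumann operator, normalized so that the kinetic energy is $\frac12\int_\Sigma\psi G\psi$. The equations are [1, 14, 16]

$$
\eta_t=G\psi,\qquad
\psi_t=-\frac{|\nabla\psi|^2}{2\rho^2}+\frac{(G\psi+\nabla\zeta\cdot\nabla\psi)^2}{2\rho^2(\rho^2+|\nabla\zeta|^2)}-\kappa-g\eta+\mathrm{const}(t).\tag{1.1}
$$

We take $\eta$ and $\psi$ of mean zero. In (D) we work, as in [16], in the centre-of-mass frame: the centre of mass and the total momentum vanish initially.

### 1.2 Previous results

For the drop, local well-posedness is due to Beyer–Günther [8]. Shao [16] proved it in $H^{s+1/2}\times H^s$, $s>3$, as a first step towards the long-time problem. Baldi–Julin–La Manna [1] constructed special global solutions, the rotating waves. For general small data, I know of no result beyond the time $\varepsilon^{-1}$ given by the energy method.

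The linear frequencies of the drop are $\Lambda(n)=\sqrt{n(n-1)(n+2)}$. They contain no parameter, and they have exact resonances such as $\Lambda(8)=2\Lambda(5)$. Shao [15, Conjecture 2.3] conjectured a lifespan $\varepsilon^{-1-\alpha}$ for some $\alpha>0$, under the unproved hypothesis that there are only finitely many three-wave resonances.

For (P), Ionescu–Pusateri [12] obtained the lifespan $\varepsilon^{-5/3+}$, and Feola–Montalto–Murgante [11] recently reached $\varepsilon^{-2}$. These results concern Sobolev data on the square torus, in infinite depth, for almost every value of the parameters.

Lifespans $\varepsilon^{-N}$ for all $N$ are known for periodic water waves with a one-dimensional surface [6, 7]. In higher dimension they are known for semilinear equations [2, 5], and for quasilinear Klein–Gordon equations on spheres [10], whose dispersion has order one.

### 1.3 The result

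Let $|D|$ be $\sqrt{-\Delta}$ on the torus, and multiplication by $n$ on spherical harmonics of degree $n$. Let $\Pi_{>R}$ be its spectral projection onto $(R,\infty)$.

**Theorem.** *For each $\Gamma$ and $h$ there is a null set $\mathcal N\subset(0,\infty)$ with the following property. Consider either problem (D), or problem (P) with $g\notin\mathcal N$. Let $0<\theta\le1$, $\lambda>0$, $N\in\mathbb N$, $s\ge8$ and $\beta>0$. There is $\varepsilon_0>0$ such that, if*

$$
\|e^{\lambda|D|^\theta}\eta_0\|_{L^2}+\|e^{\lambda|D|^\theta}\psi_0\|_{L^2}\le\varepsilon\le\varepsilon_0,
$$

*then (1.1) has a unique solution $(\eta,\psi)\in C([-\varepsilon^{-N},\varepsilon^{-N}];H^{s+1/2}\times H^s)$ with these data. On this interval,*

$$
\|(\eta,\psi)\|_{H^{s+1/2}\times H^s}\le\varepsilon^{1-\beta},\qquad
\|\Pi_{>\varepsilon^{-\beta}}(\eta,\psi)\|_{H^{s+1/2}\times H^s}\le\varepsilon^N .
$$

For Gevrey data, this gives the conclusion of Shao's conjecture for every $\alpha$, without its Diophantine hypothesis. In (P), rescaling time shows that one may instead fix $g$ and take almost every surface tension. The theorem does not cover data of finite Sobolev regularity.

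### 1.4 The method

The proof has three stages.

1. We truncate the nonlinearity at a frequency $L$ that is a large fixed power of $1/\varepsilon$. The truncated solution stays small for a time $T=\varepsilon^{-N}$, because the $L^2$ norm of the modes outside a finite set $S$ is almost conserved. For the drop, $S$ comes from an elementary gap principle, and the resonances need not be classified.
2. We show that the Fourier tail of this solution is as small as $\exp(-\varepsilon^{-N-1})$. This is the main step. It uses exponential weights built from a time-dependent pseudodifferential adiabatic invariant, and an induction over finitely many frequency scales.
3. The truncation error is then exponentially small. An energy estimate that loses a factor $e^{CT}$ produces the true solution.

Conserving only the $L^2$ norm of the high modes is an idea of Bernier–Faou–Grébert [5]. Our averaging follows Weinstein [19] and [3, 4]. Grouping frequencies by their irrational parts is familiar in the study of wave resonances [13].

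## 2. Set-up

### 2.1 Hamiltonian form

System (1.1) reads $\eta_t=\delta\mathcal H/\delta\psi$, $\psi_t=-\delta\mathcal H/\delta\eta$ on mean-zero functions [1, 8, 14]. Here $\mathcal H$ is the sum of the kinetic energy, the surface area and $\frac g2\int\eta^2$, normalized by $\mathcal H(0)=0$.

In (D) we add to $\mathcal H$ the term $\frac3{8\pi}|\mathbf c|^2$, where $\mathbf c=\frac14\int_\Sigma\rho^4x$ is the first moment of the drop. This adds the pressure $\frac3{4\pi}\mathbf c\cdot y$ at each boundary point $y$, and the momentum balance becomes $\mathbf c''=-\mathbf c$. Our data have $\mathbf c(0)=\mathbf c'(0)=0$. So $\mathbf c\equiv0$ in both the original and the modified system, and they have the same solutions.

The frequency set $\Xi$ is $\mathbb N_0$ on the sphere and the dual lattice on the torus. We write $\Pi_\xi$ for the corresponding projections, $f(D)=\sum f(\xi)\Pi_\xi$, and $E_R$ for the range of $\Pi_{\le R}$. The quadratic part of $\mathcal H$ is $\mathcal H_2=\frac12\int(\psi\,a(D)\psi+\eta\,b(D)\eta)$, where

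$$
\begin{array}{lll}
\text{(D):}& a(n)=n,& b(1)=1,\quad b(n)=(n-1)(n+2)\ \ (n\ge2),\\
\text{(P):}& a(\xi)=|\xi|\tanh(h|\xi|),& b(\xi)=g+|\xi|^2.
\end{array}
$$

We add a decoupled zero mode by redefining $a(0)=1$, and setting $b(0)=1$ in (D). Put $\Lambda=\sqrt{ab}$ and $\Upsilon^{\pm1}=(b/a)^{\pm1/4}$, except that $\Upsilon^{\pm1}(0)=0$. For $u=\Upsilon\eta+i\Upsilon^{-1}\psi$ the system is

$$
u_t=-i\nabla H(u),\qquad H=\tfrac12\langle\Lambda u,u\rangle+F(u),\qquad F(u)=(\mathcal H-\mathcal H_2)(\Upsilon^{-1}\operatorname{Re}u,\Upsilon\operatorname{Im}u).\tag{2.1}
$$

Gradients and Hessians refer to $\langle u,v\rangle=\operatorname{Re}\int u\bar v$. We write $\|\cdot\|_s$ for the $H^s$ norm, and $\|\cdot\|$ for the $L^2$ norm or the operator norm on $L^2$.

**Lemma 1.** *For each $s\ge6$, near $0\in H^s$ we have $\nabla F(u)=\sum_{l\ge2}F_l(u,\dots,u)$, where $F_l$ is symmetric, real-multilinear, and*
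$$\|F_l(u_1,\dots,u_l)\|_{s-3/2}\le C_s^l\prod\|u_i\|_s .$$

*Proof.* This is the standard analyticity of $G$ [1, 14]. We recall the argument for later use. Let $O$ be the unit ball in (D), and $\Sigma\times(-h,0)$ in (P). Let $\tilde\eta$ be the harmonic extension of $\eta$, vanishing at the bottom in (P). Map $O$ onto the fluid domain by $y\mapsto(1+3\tilde\eta(y))^{1/3}y$, respectively $(x,y)\mapsto(x,y+\tilde\eta)$.

The Dirichlet integral becomes $\int_O\mathbf a\nabla f\cdot\nabla f$. The matrix $\mathbf a$ is an analytic function of $(y,\tilde\eta,\nabla\tilde\eta)$, of $\nabla\tilde\eta$ alone in (P), and equals $1$ when $\eta=0$. Then $G=G[\mathbf a]$ is the Dirichlet-to-conormal map of $\operatorname{div}(\mathbf a\nabla\,\cdot)$.

For $\sigma=s-\frac14$, the space $H^{\sigma-1/2}(O)$ is an algebra. A Neumann series therefore shows that $\eta\mapsto G(\eta)$ is analytic from a ball of $H^\sigma$ to $\mathcal L(H^\sigma,H^{\sigma-1})$. Since $u\in H^s$ means $(\eta,\psi)\in H^{s+1/4}\times H^{s-1/4}$, the claim follows from (1.1). ∎

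The maps $F_l$ are *equivariant*: they commute with rotations in (D) and with translations in (P). Every bounded equivariant real-multilinear map obeys the following **triangle rule**. If the inputs have frequencies $\xi_1,\dots,\xi_l$, then on the torus the output frequencies have the form $\pm\xi_1\pm\dots\pm\xi_l$. On the sphere they lie in $[\xi_1-\xi_2-\dots-\xi_l,\ \xi_1+\dots+\xi_l]$, by the Clebsch–Gordan rule.

### 2.2 Pseudodifferential operators

Let $\mathsf c$ be complex conjugation. We denote by $\Psi^\alpha$ the Fréchet space of real-linear operators $V+W\mathsf c$, where $V,W$ are complex-linear operators in Hörmander's class $\Psi^\alpha_{1,0}(\Sigma)$. Equivalently, these are $2\times2$ matrices of operators acting on $(\operatorname{Re}u,\operatorname{Im}u)$. An operator is *scalar* if it commutes with $i$ and $\mathsf c$. We use the following standard facts [17].

- Composition is continuous. The commutator is continuous from $\Psi^\alpha\times\Psi^{\alpha'}$ to $\Psi^{\alpha+\alpha'-1}$ when both operators are complex-linear, or when one is scalar.
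- A symbol $f(\xi)$ of order $\alpha$ gives $f(D)\in\Psi^\alpha$, continuously.
- If $A$ is *supported in $E_R$*, meaning $A=\Pi_{\le R}A\Pi_{\le R}$ with $R\geq1$, then each $\Psi^\alpha$ seminorm of $A$ is at most $CR^C\|A\|$.
- For complex-linear $V$, put $V_j=\sum_\xi\Pi_{\xi+j}V\Pi_\xi$. The maps $V\mapsto V_j$ are continuous on $\Psi^\alpha$, uniformly in $j$. Indeed, $V_j$ is a Fourier coefficient of the conjugates of $V$ by translations on the torus, and by $e^{it|D|}$ on the sphere, where Egorov's theorem applies.

We say that $V+W\mathsf c$ has *bandwidth* at most $R$ if $V_j=W_j=0$ for $|j|>R$. By the triangle rule, an equivariant operator-valued polynomial of degree $k$ in $z\in E_R$ has bandwidth at most $kR$.

Fix a finite family of vector fields $Z_i$, and functions $e_p$ that embed $\Sigma$ in a Euclidean space, as follows.

- On the sphere, $e_p=x_p$. The $Z_i$ are the three rotation fields and the three fields $\nabla x_p$. They span the conformal Lie algebra.
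- On the torus, the $e_p$ are $\cos(\gamma\cdot x)$ and $\sin(\gamma\cdot x)$, with $\gamma$ in a basis of $\Xi$. The $Z_i$ are the fields $\partial_l$ and $e_p\partial_l$.

In both cases $\Delta$ and $e_p\Delta$ are quadratic polynomials in the $Z_i$. On the sphere this follows from $[\nabla x_p\cdot\nabla,\Delta]=2x_p\Delta$.

Put $\delta_iA=[Z_i,A]$. For a word $w=(i_1,\dots,i_k)$, put $\delta^w=\delta_{i_1}\cdots\delta_{i_k}$, and define
$$|A|_k=\max_{|w|\le k}\|\delta^wA\|.$$
On the sphere, the next lemma is essentially a theorem of Taylor [18].

**Lemma 2.** *An operator belongs to $\Psi^0$ if and only if all $|A|_k$ are finite, and these norms define the topology of $\Psi^0$. Consequently there are an integer $k_0\ge1$ and a continuous seminorm $p$ on $\Psi^1$ such that*
$$\|[X,B]\|\le p(X)|B|_{k_0}\qquad(X\in\Psi^1\text{ scalar},\ B\in\Psi^0).\tag{2.2}$$

*Proof.* By the Coifman–Meyer theorem [9], $A\in\Psi^0$ if and only if $A$ and all its iterated commutators with smooth vector fields are bounded on $L^2$.

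For $\alpha\in\mathbb Z$, let $\mathcal C^\alpha$ consist of the operators $A$ such that every $\delta^wA$ is bounded $H^{\sigma+\alpha}\to H^\sigma$ for all $\sigma\in\mathbb Z$. Then $\Psi^\alpha\subset\mathcal C^\alpha$ and $\mathcal C^\alpha\mathcal C^{\alpha'}\subset\mathcal C^{\alpha+\alpha'}$. Since the $Z_i$ span the tangent spaces, finiteness of all $|A|_k$ implies $A\in\mathcal C^0$.

For $A\in\mathcal C^0$,
$$[e_p,A](1-\Delta)=[e_p,A]-[e_p\Delta,A]+e_p[\Delta,A]\in\mathcal C^1,$$
so $[e_p,A]\in\mathcal C^{-1}$. Write a smooth function $f$ as a Fourier integral of the functions $e^{i\tau\cdot e}$, and apply Duhamel's formula to their commutators with each entry of $A$. This gives $[f,A]\in\mathcal C^{-1}$. Hence $[fZ_i,A]\in\mathcal C^0$. So $\mathcal C^0$ is stable under commutators with all smooth vector fields, and $\mathcal C^0=\Psi^0$.

The open mapping theorem identifies the topologies. Continuity of the commutator gives (2.2). ∎

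### 2.3 Parameters and conventions

By time reversibility, it suffices to work on $[0,T]$ with $T=\varepsilon^{-N}$. Set

$$
J=2N+2,\qquad n_0=\varepsilon^{-(N+2)/\theta},\qquad n_{j+1}=n_j^{64k_0},\qquad L=n_J^3,
$$
$$
\ell=(\log\tfrac1\varepsilon)^{2/\theta},\qquad K=\Big\lceil\exp\sqrt{\log\tfrac1\varepsilon}\Big\rceil.
$$

Thus $L$ is a fixed power of $1/\varepsilon$. Next we choose a large integer $M$ and put $r=2M$. Finally we take $\varepsilon$ small.

Constants $C$ may depend on $M$, but not on $\varepsilon$, $t$ or the data. Note that $K^C\le\varepsilon^{-\gamma}$ for any fixed $\gamma>0$ when $\varepsilon$ is small.

The notation $L^{O(1)}$ always has an exponent **independent of $M$**. A quantity is *negligible* if it is at most $\varepsilon^ML^{O(1)}$. An operator is *negligible in $\Psi^0$* if each of its seminorms is negligible. The proof needs finitely many inequalities of the form $\varepsilon^ML^{O(1)}\le1$, and $M$ is chosen so that they hold.

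Fix an even Gevrey-2 function $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Gevrey-2 means $|\chi^{(k)}|\le(Ck^2)^k$ for $k\ge1$. Put
$$\chi_L=\chi(|D|/L),\qquad F_L(u)=F(\chi_Lu),\qquad H_L=\tfrac12\langle\Lambda u,u\rangle+F_L .$$
Let $U(t)\in E_L$ solve the ordinary differential equation
$$U_t=-i\nabla H_L(U),\qquad U(0)=\Pi_{\le L}u_0.\tag{2.3}$$

## 3. Small divisors

**Lemma 3.** *In (D), and in (P) for $g$ outside a null set depending only on $\Gamma$ and $h$, the following holds for small $\varepsilon$. There is a set $S\subset\Xi$, symmetric in (P), with*
$$\{|\xi|\le r\ell\}\subset S\subset\{|\xi|\le K\},$$
*such that*
$$|\Lambda(\xi')-\omega|\ge K^{-C},\qquad|\Lambda(\xi')+\Lambda(\xi'')-\omega|\ge K^{-C}\tag{3.1}$$
*whenever $\xi',\xi''\notin S$ and $\omega=\sum_{j=1}^k\pm\Lambda(\xi_j)$, with $k\le r$ and $\xi_j\in S$.*

*Proof.* We may assume $|\xi'|,|\xi''|\le CK$, since otherwise the divisor is at least $1$.

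**The drop.** Say that $n$ has *class* $d$ if $d$ is the squarefree part of the integer $\Lambda(n)^2$. For $n\ge2$, the *type* of $n$ is the triple of squarefree parts of $n-1$, $n$ and $n+2$. A prime $p\ge5$ divides at most one of these three numbers. So each entry of the type divides $6d$, and class $d$ contains at most $\tau(6d)^3$ types, where $\tau$ is the divisor function.

Suppose that $2\le n<n'$ have the same type. Then $f(t)=\sqrt{(n+t)(n'+t)}$ is an integer at $t=-1,0,2$. Also $f''=-(n'-n)^2/(4f^3)<0$. Hence, for some $t_*\in(-1,2)$,

$$
1\le3f(0)-2f(-1)-f(2)=-3f''(t_*)\le\frac34\,\frac{(n'-1)^{1/2}}{(n-1)^{3/2}}.
$$

Thus $n'-1>(n-1)^3$, and each type has $O(\log\log K)$ elements up to $K$.

A class that meets $[0,r\ell]$ has $d\le2(r\ell)^3$. The divisor bound $\tau(n)=n^{o(1)}$ then gives $\tau(6d)^3\le(\log\frac1\varepsilon)^{1/4}$. So the class has $o(\log K)$ elements up to $K$. But $[r\ell,K]$ contains at least $C^{-1}\log K$ disjoint intervals $(k,4rk]$. One of them, $(k_d,4rk_d]$, contains no element of the class.

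Let $S$ consist of the elements $n\le k_d$ of each class $d$ that meets $[0,r\ell]$.

Let $d$ be the class of $\xi'$. The terms of class $d$ in either divisor have a positive sum. This is clear if the class does not meet $S$. Otherwise the sum is at least $(4rk_d)^{3/2}-2rk_d^{3/2}$, because $n^{3/2}\le\Lambda(n)\le2n^{3/2}$ for $n\ge1$.

Square roots of distinct squarefree integers are linearly independent over $\mathbb Q$. So the divisor is a nonzero algebraic integer of degree at most $2^{r+2}$. Its conjugates are $O(K^{3/2})$, and its norm has modulus at least $1$. This proves (3.1).

**The torus.** For each large integer $K$, choose $k\in[K/2,K]$ such that no lattice point has $k<|\xi|\le k+K^{-2}$. Put $S=\{|\xi|\le k\}$, which does not depend on $g$.

Let $f(g)$ be one of the divisors, with $g$ in a compact interval of $(0,\infty)$. With $t(\xi)=(g+|\xi|^2)^{-1}$ we have $\partial_g^l\Lambda(\xi)=\gamma_l\,t(\xi)^l\Lambda(\xi)$, where the $\gamma_l$ are nonzero constants. At a given $g$, put $p(t)=\prod_j(t(\xi_j)-t)=\sum p_lt^l$. Then

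$$
\sum_{l\le r}p_l\gamma_l^{-1}f^{(l)}(g)=\sum_{\xi}p(t(\xi))\Lambda(\xi)\ge K^{-C},
$$

where the second sum runs over the one or two frequencies outside $S$. Therefore $\max_{l\le r}|f^{(l)}(g)|\ge K^{-C}$ everywhere, while $\|f\|_{C^{r+1}}\le K^C$.

Split the interval into $K^C$ pieces, on each of which one fixed derivative has modulus at least $K^{-C}$. The usual sublevel estimate gives $|\{|f|\le\sigma\}|\le K^C\sigma^{1/r}$ for $\sigma\le1$. There are at most $K^C$ divisors. Take $\sigma$ to be a large negative power of $K$, and apply the Borel–Cantelli lemma in $K$. A countable union over $r$ and over intervals gives the null set. ∎

## 4. Long commutators

In this section $\varepsilon^{-1}\le m\le L$. Call an operator *regular* if
$$|A|_k\le L^{O(1)}(Cm^5)^k\qquad(0\le k\le m),\tag{4.1}$$
with constants independent of $k$. A product of boundedly many regular operators is regular, and so is a sum of $K^C$ of them.

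Each $Z_i$ and $Z_i^*$ maps $E_R$ to $E_{R+C}$ with norm $O(R+1)$. So an operator of norm $L^{O(1)}$ supported in $E_m$ is regular. On the torus, multiplication by $e^{ij\cdot x}$ with $|j|\le m$ is regular as well.

For a word $w$ of length $k$, put $\pi_t=e^{t_1Z_{i_1}}\cdots e^{t_kZ_{i_k}}$ and $|t|=\sum|t_l|$. Then $\pi_tf=f\circ\gamma_t$. The map $\gamma_t$ extends holomorphically to small complex $t$ and is $O(|t|)$-close to the identity, uniformly in $w$.

Call $A$ *$\tau$-analytic* between two Sobolev spaces if, for every word, $\pi_tA\pi_t^{-1}$ extends holomorphically to $|t|<\tau$ with norm at most $C$. Since $\delta^wA=\partial_{t_1}\cdots\partial_{t_k}(\pi_tA\pi_t^{-1})|_{t=0}$, Cauchy's estimates then bound $\delta^wA$ between these spaces by
$$C(k/\tau)^k.\tag{4.2}$$

**Lemma 4.** *Let $|f|\le L^{O(1)}$ on $\Xi$. Suppose that for $|\xi|\ge C$ it is the restriction of a smooth function with*
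$$|\partial^\gamma f(\xi)|\le L^{O(1)}(Cm^3)^{|\gamma|}|\xi|^{-1-|\gamma|}\qquad(|\gamma|\le2m).$$
*Then $f(D)$ is regular.*

*Proof.* Using a Gevrey-2 partition of unity, write $f$ as a part of bounded frequency plus dyadic pieces $f_\nu$ supported where $|\xi|\sim\nu$.

Let $B_\nu=(1-\nu^{-2}\Delta)^{-1}$. Put $\mathbf B=B_\nu$ on the sphere, and $\mathbf B=(B_\nu,-i\nu^{-1}\nabla B_\nu)$ on the torus. Its components are commuting self-adjoint operators. The difference $\pi_t\Delta\pi_t^{-1}-\Delta$ is a second-order operator with coefficients $O(|t|)$. A Neumann series shows that $\mathbf B$ is $C^{-1}$-analytic on $L^2$, uniformly in $\nu$.

Duhamel's formula expresses $\delta^we^{i\sigma\cdot\mathbf B}$ as a sum over the at most $k^k$ partitions of the $k$ letters of $w$. With (4.2), this gives
$$|e^{i\sigma\cdot\mathbf B}|_k\le(Ck^2)^k(1+|\sigma|)^k .$$

Where $|\xi|\sim\nu$, the vector $\xi/\nu$ is a uniformly analytic function of the joint eigenvalue of $\mathbf B$. So $f_\nu(D)=\tilde f_\nu(\mathbf B)$, where $\tilde f_\nu$ has fixed compact support and its derivatives of order $k\le2m$ are at most $L^{O(1)}\nu^{-1}(Cm^3)^k$. Fourier inversion gives
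$$|f_\nu(D)|_k\le L^{O(1)}\nu^{-1}(Ck^2)^k(Cm^3)^{k+4}.$$
Summing over $\nu$ gives (4.1). ∎

**Lemma 5.** *(i) For $u\in E_R$, $R\ge1$, each $\Psi^{3/2}$ seminorm of the Taylor term of degree $l$ of $F''(u)$ is at most $CR^C\|u\|^l$, with $C$ depending on $l$. Its off-diagonal entries obey the same bounds in $\Psi^1$.*

*(ii) If $u\in E_m$ and $\|u\|_6$ is small, then $F_L''(u)$ is regular.*

*Proof.* Put
$$\mathfrak b=\frac{G\psi+\nabla\zeta\cdot\nabla\psi}{\rho^2(\rho^2+|\nabla\zeta|^2)},\qquad\mathfrak v=\rho^{-2}\nabla\psi-\mathfrak b\nabla\zeta .$$
Polarize the $\eta$-gradient of the kinetic energy, which appears in (1.1). This gives $(G'(\eta)\dot\eta)\psi=-G(\mathfrak b\dot\eta)-\operatorname{div}(\mathfrak v\dot\eta)$. Consequently

$$
\mathcal H_{\psi\psi}=G,\qquad\mathcal H_{\psi\eta}=\mathcal H_{\eta\psi}^*=-G\mathfrak b-\operatorname{div}(\mathfrak v\,\cdot),\qquad\mathcal H_{\eta\eta}=\mathfrak bG\mathfrak b+\mathcal D+\mathcal K.\tag{4.3}
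$$

Here $\mathcal D$ is a second-order differential operator. Its coefficients are analytic functions of $x$ and of the derivatives of order at most two of $\eta$, $\psi$ and $G\psi$. Also $\mathcal K=\frac3{4\pi}\sum_p\rho x_p\otimes\rho x_p$ in (D), and $\mathcal K=0$ in (P).

Let $u\in E_R$ with $\|u\|_6$ small. The following argument also applies to complex multiples of $(\eta,\psi)$ by factors of modulus at most one.

By Bernstein's inequality, a function in $E_{R'}$ extends to a complex $\tau$-neighbourhood of $\Sigma$ with its supremum multiplied by at most $e^{CR'\tau}$. The Taylor term of degree $l$ of $G\psi$ lies in $E_{lR}$ and has $C^2$ norm at most $(C\|u\|_6)^l$. So all coefficients in (4.3) extend boundedly to a complex $(CR)^{-1}$-neighbourhood of $\Sigma$. The same is true of the first derivatives of $\mathfrak b$ and $\mathfrak v$.

To treat $G$, extend the $Z_i$ to $O$. In (P) extend them independently of $y$. In (D) extend them as the polynomial generators of the Möbius group of the ball. A change of variables in the Dirichlet integral gives
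$$\pi_tG[\mathbf a]\pi_t^{-1}=\mathcal J_t^{-1}G[\mathbf a_t],\qquad\mathbf a_t=\det(d\gamma_t)\,(d\gamma_t)^{-1}(\mathbf a\circ\gamma_t)(d\gamma_t)^{-\top},$$
where $\mathcal J_t$ is the Jacobian of $\gamma_t$ on $\Sigma$.

In (D), $\tilde\eta$ is a polynomial of degree at most $R$. In (P), it is a trigonometric polynomial in $x$ with frequencies at most $R$. By the Markov and Bernstein inequalities, $\mathbf a_t$ is holomorphic for $|t|<(CR^2)^{-1}$, with $\|\mathbf a_t-1\|_{L^\infty}\le\frac12$. By Lax–Milgram, $G$ is $(CR^2)^{-1}$-analytic from $H^{1/2}$ to $H^{-1/2}$.

(i) Let $G_l$ be the Taylor term of degree $l$ of $G$. By Cauchy's formula it obeys the same bounds as $G$. So (4.2) gives
$$|(1-\Delta)^{-1/4}G_l(1-\Delta)^{-1/4}|_k\le C_kR^{2k}.$$
By Lemma 2, $G_l\in\Psi^1$ with seminorms at most $CR^C$. Now use (4.3), homogeneity, and
$$F''(u)=\mathbf Y\,(\mathcal H''(\eta,\psi)-\mathcal H''(0))\,\mathbf Y,\qquad\mathbf Y=\operatorname{diag}(\Upsilon^{-1},\Upsilon),$$
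noting that $\Upsilon$ has order $\frac14$.

(ii) Take $R=m$. We have shown that $\mathcal H''$ is $(Cm^2)^{-1}$-analytic from $H^2$ to $H^{-2}$. So $(1-\Delta)^{-1}\mathcal H''(1-\Delta)^{-1}$ is $(Cm^2)^{-1}$-analytic on $L^2$, hence regular. The multipliers $(1-\Delta)\Upsilon^{\pm1}\chi_L$ are regular by Lemma 4. ∎

**Lemma 6.** *Let $A$ have bandwidth at most $rK$, and let each of its $\Psi^{-1}$ seminorms be $O(L)$. Then there is a regular operator $\hat A$ such that $\hat A-A$ is negligible in $\Psi^0$.*

*Proof.* Let $\vartheta$ be a compactly supported Gevrey-2 function with integral $1$ and vanishing moments of orders $1,\dots,M$. Let $\vartheta_\sigma$ be its rescaling to scale $\sigma$, with integral $1$.

On the sphere, put
$$\hat A=\int_{\mathbb R^6}e^{t\cdot Z}Ae^{-t\cdot Z}\,\vartheta_\varepsilon(t)\,dt.$$
Taylor's formula gives $\hat A-A=O(\varepsilon^ML)$ in $\Psi^0$. The $Z_i$ form a basis of a Lie algebra, so $\delta_i$ acts on $e^{t\cdot Z}Ae^{-t\cdot Z}$ as an analytic vector field in $t$. Integrating by parts gives $|\hat A|_k\le C\|A\|(Ck^2/\varepsilon)^k$.

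On the torus, the operators $V,W$ in $A=V+W\mathsf c$ have the form $\sum_{|j|\le rK}e^{ij\cdot x}f_j(D)$. The $f_j$ are symbols of order $-1$ on $\mathbb R^2$ with seminorms $O(L)$. Decompose each $f_j$ dyadically, and convolve the piece at scale $\nu$ with $\vartheta_{\varepsilon\nu}$. The error is $O(\varepsilon^ML)$ as a symbol of order $-1$, and the new symbol satisfies the hypothesis of Lemma 4. ∎

The next lemma allows conjugation by $e^\Phi$ even though $\|\Phi\|$ is large.

**Lemma 7.** *Let $\Phi$ and $B$ be regular, with $\|\Phi\|\le2m^{1/2}$. Assume $\gamma:=m^{-8k_0}\ge2/L$ and $q\ge1/L$. There is an integer $k_1$, independent of $M$, such that the conditions*
$$\|[\delta^w\Phi,B']\|\le\gamma|B'|_{k_0}\quad(|w|\le k_1,\ B'\in\Psi^0),\qquad|B|_{k_1}\le q\tag{4.4}$$
*imply $\|e^{\tau\Phi}Be^{-\tau\Phi}\|\le4q$ for $0\le\tau\le1$.*

*Proof.* Since $m\ge1/\varepsilon$, we can choose $k_1$, independent of $M$, so that the right side of (4.1) is at most $L^{-1}m^{7k}$ for $k>k_1$. Together with (4.4), this gives
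$$|B|_k\le qm^{7k},\qquad\|[\delta^w\Phi,B']\|\le\gamma m^{7|w|}|B'|_{k_0}\qquad(k,|w|\le m).$$

We claim that
$$|\operatorname{ad}_\Phi^nB|_k\le q\big((n+1)m^7\big)^k\qquad\text{for }k\le m-nk_0.$$
This holds for $n=0$. If it holds for $n$, and $k\le m-(n+1)k_0$, the Leibniz rule gives

$$
|\operatorname{ad}_\Phi^{n+1}B|_k\le\sum_{l=0}^k\binom kl\gamma m^{7l}\,q\big((n+1)m^7\big)^{k-l+k_0}\le q\,\gamma m^{8k_0}\big((n+2)m^7\big)^k .
$$

This proves the claim. In particular, $\|\operatorname{ad}_\Phi^nB\|\le q$ for $n\le m/k_0$. For larger $n$,
$$\|\operatorname{ad}_\Phi^nB\|/n!\le q(4m^{1/2})^n/n!\le q2^{-n}.$$
Summing the series $\sum\tau^n\operatorname{ad}_\Phi^nB/n!$ proves the lemma. ∎

## 5. Normal forms

### 5.1 A finite-dimensional change of variables

Let $\Pi_S=\sum_{\xi\in S}\Pi_\xi$, with range $E_S$. We decompose functions as $z+v$, with $z\in E_S$ and $v\perp E_S$.

For $k=2,\dots,r$ in turn, we remove from $H_L$ the Taylor term of degree $k$ in $z$ and degree one in $v$. By the triangle rule, this term involves only $\Pi_{\le kK}v$. In complex eigenfunction coordinates, each of its monomials is an eigenvector of the Poisson bracket with $\frac12\langle\Lambda u,u\rangle$, with eigenvalue $\pm i(\Lambda(\xi')-\omega)$.

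By (3.1), the usual Birkhoff step removes this term. Its generator is a polynomial on $E_{rK}$ with coefficients $O(K^C)$, invariant under rotations or translations.

Composing the time-one flows gives an equivariant symplectic map $\Theta$. It acts only on the $E_{rK}$ component. It and its inverse are holomorphic on a complex ball of radius $K^{-C}$, and $\Theta(u)=u+O(K^C\|u\|^2)$. The Hamiltonian $\tilde H=H_L\circ\Theta$ satisfies
$$(1-\Pi_S)\nabla\tilde H(z)=O(K^C\|z\|^{r+1}).\tag{5.1}$$
By Lemma 1, $\nabla\tilde H(u)-\Lambda u$ is holomorphic, and bounded in $L^2$ by $K^C$, on a complex $H^6$ ball of radius $K^{-C}$.

Write $[\,\cdot\,]_r$ for the Taylor polynomial of degree $r$ in $z$. Define

$$
X(z)=-i[\Pi_S\nabla\tilde H(z)]_r,\qquad Q(z)=(1-\Pi_S)[\tilde H''(z)-\Lambda]_r(1-\Pi_S),\qquad A(z)=-i(\Lambda+Q(z)).
$$

The operator $Q$ is symmetric and supported in $E_L$. As a quadratic form on $E_{rK}^\perp$, it agrees with $[F_L''(\Theta z)]_r$. Both have bandwidth at most $rK$. Therefore
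$$Q(z)=[F_L''(\Theta z)]_r+Q_{\rm low}(z),\tag{5.2}$$
where $Q_{\rm low}$ is supported in $E_{2rK}$ and has coefficients of norm at most $K^C$.

### 5.2 The linearized equation

Let $\mathcal P^\alpha$ be the class of $\varepsilon$-dependent real polynomials on $E_S$, of degree at most $r$ and with values in $\Psi^\alpha$, such that:

- each seminorm of each coefficient is at most $K^C$, where $C$ may depend on the seminorm;
- the part of degree $k$ has bandwidth at most $kK$.

There are at most $K^C$ monomials. **All algebra in these classes is done modulo terms of degree greater than $r$.**

Let $\partial$ be differentiation along the vector field $X$. Let $\partial_0$ be differentiation along its linear part $-i\Lambda z$. Both preserve $\mathcal P^\alpha$. On a monomial in the coordinates of $z$ and their conjugates, $\partial_0$ is multiplication by $-i\omega$, with $\omega$ as in Lemma 3.

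Define the parity classes
$$\mathcal P^\alpha_\pm=\{B\in\mathcal P^\alpha:\ \mathsf cB\mathsf c\mp B\in\mathcal P^{\alpha-1/2}\}.$$
Signs multiply under composition. They also multiply under commutators of complex-linear elements, with a gain of one order.

The multipliers $\chi_L$ are bounded in $\Psi^0$. So Lemma 5(i) and (5.2) give $Q\in\mathcal P^{3/2}_+$ and $A\in\mathcal P_-^{3/2}$.

**The unperturbed invariant $I_0$.** On the sphere, put $I_0(n)=n$.

On the torus, call a unit vector *resonant* if it is orthogonal to some $j\in\Xi$ with $0<|j|\le rK$. Distinct resonant vectors are separated by angles of at least $(CK^2)^{-1}$. Consider the norm $\max_e e\cdot\xi$, the maximum being taken over resonant $e$. Average it over rotations, using an even Gevrey-2 probability density rescaled to angles in $[-K^{-3},K^{-3}]$. Call the result $I_0$.

Then $I_0$ is a norm, $|\xi|/2\le I_0(\xi)\le|\xi|$, and
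$$|\partial^\gamma I_0(\xi)|\le(CK^3|\gamma|^2)^{|\gamma|}|\xi|^{1-|\gamma|}\qquad(|\gamma|\ge1).\tag{5.3}$$
Within an angle $(CK^2)^{-1}$ of each resonant $e$, the function $I_0(\xi)$ is a constant multiple of $e\cdot\xi$.

In both geometries, the multiplier $I_0=I_0(D)$ is a scalar element of $\mathcal P^1$.

**Proposition 8.** *(i) There is $\mathcal T\in\mathcal P^0$, with $\mathcal T(0)=1$ and $\mathcal T-1$ supported in $E_L$, such that*
$$A^\flat=\mathcal T^{-1}(A\mathcal T-\partial\mathcal T)\in\mathcal P_-^{3/2}$$
*is complex-linear and skew-adjoint.*

*(ii) There are $I,I_{\rm sc}\in\mathcal P^1$, both equal to $I_0$ at $z=0$, such that $I_{\rm sc}$ is scalar and*
$$I-I_{\rm sc}\in\mathcal P^{1/2},\qquad\partial I+[I,A]\in\mathcal P^{1/2}.$$

*Proof.* We apply transformations
$$A\mapsto e^{-Y}Ae^Y-e^{-Y}\partial e^Y,\tag{5.4}$$
with $Y$ homogeneous of degree $k=1,\dots,r$ in turn. The right side is a finite sum of iterated commutators of $Y$ with $A$ and with $\partial Y$. Terms of degree less than $k$ do not change. The term $A^{(k)}$ of degree $k$ changes by $-[i\Lambda,Y]-\partial_0Y$.

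(i) Call $B$ *Hamiltonian* if $iB$ is symmetric. Such operators form a Lie algebra. The operator $V+W\mathsf c$ is Hamiltonian exactly when $V$ is skew-adjoint and $W$ equals its transpose.

Let $W\mathsf c$ be the antilinear part of $A^{(k)}$. To remove it with $Y=V\mathsf c$, we must solve
$$i(\Lambda V+V\Lambda)+\partial_0V=W.\tag{5.5}$$
Inductively, $W$ has only input and output frequencies in $\{|\xi|\le L\}\setminus S$. For the coefficient of a monomial with frequency $\omega$, put
$$V=-i\sum_jW_jf_j(D),\qquad f_j(\xi)=\frac1{\Lambda(\xi+j)+\Lambda(\xi)-\omega}\quad\text{if }\xi,\xi+j\in\Xi\setminus S,$$
with $f_j=0$ otherwise.

By (3.1), $|f_j|\le K^C$. For $|\xi|\ge K^2$, the function $f_j$ is a symbol of order $-\frac32$ with bounded seminorms. Hence $V\in\mathcal P^0$. It equals its transpose and has the same frequency support property as $W$.

Equation (5.5) gives $V-(2i\Lambda)^{-1}W\in\mathcal P^{-1}$, so $Y\in\mathcal P^0_+$. Thus (5.4) keeps $A$ Hamiltonian and in $\mathcal P_-^{3/2}$. After $r$ steps the operator is complex-linear, hence skew-adjoint. Let $\mathcal T$ be the ordered product of the factors $e^Y$.

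(ii) For $|j|\le rK$, define cutoffs $\tau_j$ as follows. Put $\tau_j(\xi)=1$ if $j=0$ or $|\xi|\le K^{10}$. Otherwise put
$$\tau_j(\xi)=0\ \text{ on the sphere},\qquad\tau_j(\xi)=\chi\Big(K^3\frac{j\cdot\xi}{|j||\xi|}\Big)\ \text{ on the torus}.$$
Where $\tau_j\neq1$, Taylor's formula gives $|\Lambda(\xi+j)-\Lambda(\xi)|\ge C^{-1}K^{-3}|\xi|^{1/2}$.

For complex-linear $B$, put

$$
\langle B\rangle=\sum_jB_j\tau_j(D),\qquad\mathcal LB=-i\sum_jB_j\,\frac{1-\tau_j(D)}{\Lambda(D+j)-\Lambda(D)}.
$$

Then $[i\Lambda,\mathcal LB]=B-\langle B\rangle$. The multipliers to the right of $B_j$ are real. On the torus they are also unchanged under $(j,\xi)\mapsto(-j,-\xi)$. Hence $\langle\cdot\rangle$ preserves $\mathcal P^\alpha_\pm$, and $\mathcal L$ maps $\mathcal P^\alpha_\pm$ to $\mathcal P^{\alpha-1/2}_\mp$.

Moreover, $I_0(\xi+j)=I_0(\xi)$ whenever $|\xi|>K^{10}$ and $\tau_j(\xi)\ne0$. On the sphere this is trivial. On the torus, if $j\ne0$, both $\xi$ and $\xi+j$ lie within an angle $CK^{-3}$ of a resonant vector $e\perp j$, and there $I_0$ is a multiple of $e\cdot\xi$. It follows that
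$$[I_0,\langle B\rangle]\in\mathcal P^0\qquad(B\in\mathcal P^{3/2}\text{ complex-linear}).\tag{5.6}$$

Starting from $A^\flat$, apply (5.4) with the complex-linear generators
$$Y=\mathcal LA^{(k)}-\mathcal L\partial_0\mathcal LA^{(k)}\in\mathcal P^1_+ .$$
Commutators with $Y$ preserve the complex-linear part of each $\mathcal P^\alpha_\pm$. The new term of degree $k$ is
$$\langle A^{(k)}-\partial_0\mathcal LA^{(k)}\rangle+\partial_0\mathcal L\partial_0\mathcal LA^{(k)},$$
and its last summand lies in $\mathcal P^{1/2}$.

After $r$ steps we obtain a complex-linear operator $A^\natural=-i\Lambda+\langle B\rangle+B'$, with $B\in\mathcal P^{3/2}$ and $B'\in\mathcal P^{1/2}$. By (5.6), $[I_0,A^\natural]\in\mathcal P^{1/2}$.

Let $\mathcal U$ be the ordered product of these factors $e^Y$. Put
$$I_1=\mathcal UI_0\mathcal U^{-1}\in\mathcal P^1_+,\qquad I_{\rm sc}=\tfrac12(I_1+\mathsf cI_1\mathsf c),\qquad I=\mathcal TI_1\mathcal T^{-1}.$$
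Then $I_{\rm sc}$ is scalar, $I_1-I_{\rm sc}\in\mathcal P^{1/2}$ and $[\mathcal T,I_{\rm sc}]\in\mathcal P^0$. So $I-I_{\rm sc}\in\mathcal P^{1/2}$. Finally,
$$\partial I+[I,A]=\mathcal T\mathcal U[I_0,A^\natural]\mathcal U^{-1}\mathcal T^{-1}\in\mathcal P^{1/2}.\qquad∎$$

## 6. The truncated solution stays small

**Proposition 9.** *The solution of (2.3) exists on $[0,T]$ and has the form $U=\Theta(z+v)$, with*
$$\|z\|\le C\varepsilon,\qquad\|v\|\le\varepsilon^M,\qquad z_t-X(z)\ \text{negligible}.$$
*The propagator of $y_t=A(z(t))y$ has norm at most $2$ on $L^2$ between any two times in $[0,T]$.*

*Proof.* For small $\varepsilon$ the data satisfy $\|\Pi_{>\ell}u_0\|\le e^{-\lambda\ell^\theta/2}\le\varepsilon^r$. The Taylor polynomial of degree $r$ of $\Theta^{-1}$ maps $E_\ell$ into $E_{r\ell}\subset E_S$. Hence $\|v(0)\|\le C\varepsilon^{2M}$.

Consider an interval $[0,T']\subset[0,T]$ on which $\|z\|\le K\varepsilon$ and $\|v\|\le\varepsilon^M$. There $\|v\|_6\le CL^6\varepsilon^M$ and $\|U\|_6\le K^C\varepsilon$. So $F_L(U)=O(K^C\varepsilon^3)$, and conservation of $H_L$ gives $\|z\|\le C\varepsilon$.

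By (5.1) and Taylor's formula,
$$z_t=X(z)+O(L^7\varepsilon^M),\qquad v_t=A(z)v+O(L^{13}\varepsilon^{2M})\qquad\text{in }L^2.\tag{6.1}$$

The operator $\mathcal T(z(t))=1+O(K^C\varepsilon)$ is invertible on $L^2$. Without truncation of degrees, $A\mathcal T-\partial\mathcal T-\mathcal TA^\flat$ consists of terms of degree greater than $r$. They have order at most $\frac32$ and are supported in $E_L$, so they are negligible on $L^2$.

By (6.1), the substitution $y=\mathcal T(z(t))y_1$ therefore turns $y_t=Ay$ into an equation whose generator is skew-adjoint up to a negligible bounded operator. This proves the propagator bound on $[0,T']$.

Duhamel's formula now gives $\|v\|\le CTL^{13}\varepsilon^{2M}\le\frac12\varepsilon^M$. Both assumptions have been improved, so they hold on all of $[0,T]$. ∎

For any fixed $\sigma$, if $M$ is large enough, it follows that
$$\|U\|_\sigma\le K^C\varepsilon,\qquad\|\Pi_{>rK}U\|_\sigma\le\varepsilon^{N+1}\qquad\text{on }[0,T].\tag{6.2}$$

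## 7. Exponentially small tails

**Proposition 10.** *Put $\varrho_0=\varepsilon^M$, and $\varrho_j=\exp(-\varepsilon^{-j/2})$ for $1\le j\le J$. Then*
$$\|\Pi_{>n_j}U(t)\|\le\varrho_j\qquad(0\le t\le T,\ 0\le j\le J).$$

*Proof.* The case $j=0$ holds because $\Pi_{>n_0}U=\Pi_{>n_0}v$. Assume the claim for some $j<J$, and put

$$
\varrho=\varrho_j,\qquad m=n_j^2,\qquad\mu=n_{j+1}=m^{32k_0},\qquad P=3\varepsilon^{-(j+1)/2},\qquad\varphi(\xi)=\frac{P\,I_0(\xi)}{\mu+I_0(\xi)}.
$$

Then $\varrho\le\varepsilon^M$, $P\le m^{1/2}$ and $L\ge\mu^3$. The function $\varphi$ is subadditive. It is at most $1$ for $|\xi|\le m$, and at least $P/3$ for $|\xi|\ge\mu$.

Write $U_{\rm lo}=\Pi_{\le m}U$ and $w=\Pi_{>m}U$. It suffices to prove
$$\|e^{\varphi(D)}w(t)\|\le1\qquad(0\le t\le T).\tag{7.1}$$

**Step 1: the equation for $w$.** Let $\tilde\chi=\chi(|D|/2L)$, which is the identity on $E_L$. Define
$$\tilde A=A(z)\tilde\chi=-i(\Lambda\tilde\chi+Q(z)),\qquad A_*=-i\big(\Lambda\tilde\chi+F_L''(U_{\rm lo})+Q_{\rm low}(z)\big).$$

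The operator $\tilde A$ equals $A$ on $E_L$ and is skew-adjoint on $E_L^\perp$. So its propagator has norm at most $2$. The operator $A_*$ is regular, by Lemmas 4 and 5.

Since $U_{\rm lo}=\Theta z+O(\varepsilon^M)$, formula (5.2) shows that $A_*-\tilde A$ has negligible norm. It is supported in $E_L$, so it is negligible in $\Psi^0$.

As $Q_{\rm low}w=0$, we have $w_t=A_*w+f$, where
$$f=-i\Pi_{>m}\nabla F_L(U_{\rm lo})+i\Pi_{\le m}F_L''(U_{\rm lo})w-i\Pi_{>m}\mathcal Q.$$
Here $\mathcal Q$ collects the terms of $\nabla F_L(U_{\rm lo}+w)$ that are at least quadratic in $w$.

Put $\|u\|_\varphi=\sum_\xi e^{\varphi(\xi)}\|\Pi_\xi u\|_6$. Lemma 1, the triangle rule and subadditivity give
$$\|e^{\varphi(D)}F_l(u_1,\dots,u_l)\|\le C^l\prod\|u_i\|_\varphi .$$
Also $\|u\|_\varphi\le L^8\|e^{\varphi(D)}u\|$ on $E_L$, and $\|U_{\rm lo}\|_\varphi\le\varepsilon^{1/2}$.

We estimate the three terms of $e^{\varphi(D)}f$, assuming $\|e^{\varphi(D)}w\|\le\varrho^{1/2}$.

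- In the first term, replacing $U_{\rm lo}$ by $\Pi_{\le n_j}U$ costs $L^{O(1)}\varrho$, by the induction hypothesis. After this, only the $F_l$ with $l>n_j$ contribute. Their sum is at most $e^{-n_j}\le\varrho$.
- The second term is at most $C\|w\|_6\le L^{O(1)}\varrho$, again by the induction hypothesis.
- The third term is at most $C\|w\|_\varphi^2\le L^{O(1)}\varrho$.

Thus
$$\|e^{\varphi(D)}w\|\le\varrho^{1/2}\quad\Longrightarrow\quad\|e^{\varphi(D)}f\|\le L^{O(1)}\varrho.\tag{7.2}$$

**Step 2: the resolvent of the invariant.** Put $R_0=(1+I_0/\mu)^{-1}$, so that $\varphi(D)=P(1-R_0)$. We have $R_0\in\mu^\alpha\mathcal P^{-\alpha}$ for $0\le\alpha\le1$. In the truncated algebra of §5.2, define
$$R=(1+I/\mu)^{-1}=\sum_{k=0}^r\big(-\mu^{-1}R_0(I-I_0)\big)^kR_0.$$
Define $R_{\rm sc}$ from $I_{\rm sc}$ in the same way.

Since $\mu^{-1}R_0(I-I_0)\in\mathcal P^0$, both $R$ and $R_{\rm sc}$ lie in $\mu^\alpha\mathcal P^{-\alpha}$ for $0\le\alpha\le1$. Proposition 8(ii) gives

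$$
1-R_{\rm sc}=\mu^{-1}I_{\rm sc}R_{\rm sc}\in\mu^{-1}\mathcal P^1,\qquad R_{\rm sc}-R=\mu^{-1}R(I-I_{\rm sc})R_{\rm sc}\in\mu^{-1/2}\mathcal P^0,\tag{7.3}
$$
$$
\partial R+[R,A]=-\mu^{-1}R(\partial I+[I,A])R\in\mu^{-1/2}\mathcal P^0.
$$

Now evaluate these polynomials at $z(t)$. The omitted terms of degree greater than $r$ in $\partial R+[R,A]$ come from $\partial R$ and $[R,iQ]$. They are negligible in $\Psi^0$, because $Q=Q\tilde\chi\in L^{3/2}\mathcal P^0$. Using Proposition 9, we obtain
$$R_t+[R,A]=O(K^C\mu^{-1/2})+\text{negligible}\qquad\text{in }\Psi^0.$$

Next,
$$R_t+[R,\tilde A]=(R_t+[R,A])\tilde\chi+R_t(1-\tilde\chi)-A[R,1-\tilde\chi].$$
Here $R$ and $R_t$ are $O(K^C\mu)$ in $\Psi^{-1}$, while $1-\tilde\chi$ is scalar and $O(L^{-1/2})$ in $\Psi^{1/2}$. So the last two terms are $O(K^C\mu L^{-1/2})$ in $\Psi^0$. Since $L\ge\mu^3$,
$$R_t+[R,\tilde A]=O(K^C\mu^{-1/2})+\text{negligible}\qquad\text{in }\Psi^0.\tag{7.4}$$

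**Step 3: the weight.** Apply Lemma 6 to each coefficient of $R$, obtaining a polynomial $\hat R$. Put
$$\Phi(t)=P\big(1-\hat R(z(t))\big),\qquad\mathcal E=\Phi_t+[\Phi,A_*].$$
The operators $\Phi$ and $\mathcal E$ are regular. So is $\varphi(D)$, by (5.3) and Lemma 4. Let $k_1$ be given by Lemma 7.

By (7.3), $\Phi$ is the sum of three operators: a scalar one that is $O(PK^C/\mu)$ in $\Psi^1$, one that is $O(PK^C\mu^{-1/2})$ in $\Psi^0$, and a negligible one. Since $PK^C\le m$, inequality (2.2) gives the first condition in (4.4), with $\gamma=\mu^{-1/4}$.

Both $\hat R-R$ and $A_*-\tilde A$ are negligible in $\Psi^0$, and $R-R_0=O(K^C\varepsilon)$ in $\Psi^0$. With (7.4), this gives
$$|\mathcal E|_{k_1}\le\mu^{-1/4},\qquad|\Phi-\varphi(D)|_{k_1}\le\varepsilon^{3/4}P.$$
Here we used that $k_1$ is independent of $M$. In particular $\|\Phi\|\le2P$. Lemma 7 now gives, for $0\le\tau\le1$,
$$\|e^{\tau\Phi}\mathcal Ee^{-\tau\Phi}\|\le4\mu^{-1/4},\qquad\|e^{\tau\Phi}(\Phi-\varphi(D))e^{-\tau\Phi}\|\le4\varepsilon^{3/4}P.\tag{7.5}$$

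Differentiate $e^{\tau\Phi}e^{-\tau\varphi(D)}$ and its inverse in $\tau$. The second bound in (7.5) and Gronwall's inequality give
$$\|e^\Phi e^{-\varphi(D)}\|,\ \|e^{\varphi(D)}e^{-\Phi}\|\le\exp(12\,\varepsilon^{1/4}\varepsilon^{-j/2})\le\varrho^{-1/10}.\tag{7.6}$$

**Step 4: conclusion.** The function $y=e^\Phi w$ satisfies
$$y_t=\Big(A_*+\int_0^1e^{\tau\Phi}\mathcal Ee^{-\tau\Phi}\,d\tau\Big)y+e^\Phi f.$$
By (7.5), the generator differs from $\tilde A$ by at most $\varepsilon^{N+1}$ in norm. So its propagator has norm at most $3$ on $[0,T]$.

The Gevrey assumption gives
$$\|e^{\varphi(D)}w(0)\|\le e^{P-\lambda m^\theta/2}\le\varrho.$$
As long as $\|e^{\varphi(D)}w\|\le\varrho^{1/2}$, Duhamel's formula, (7.2) and (7.6) yield
$$\|e^{\varphi(D)}w(t)\|\le3\varrho^{-1/5}\big(\varrho+TL^{O(1)}\varrho\big)\le\varrho^{3/4}.$$
By continuity this holds on all of $[0,T]$. This proves (7.1). ∎

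## 8. Proof of the theorem

Choose an integer $k$ such that $\sigma=\frac34+\frac32(k+1)\ge s+2$. Take $M$ large enough that (6.2) holds in $H^{\sigma+3/2}$.

**The truncation error.** We have
$$U_t=-i\nabla H(U)+\mathfrak e,\qquad\mathfrak e=i\big(\nabla F(U)-\chi_L\nabla F(\chi_LU)\big).$$
Put $U_1=\Pi_{\le n_J}U$. By Proposition 10 and Lemma 1,
$$\mathfrak e=i(1-\chi_L)\nabla F(U_1)+O(L^{O(1)}\varrho_J)\qquad\text{in }H^\sigma .$$
By the triangle rule, only the $F_l$ with $l\ge L/(2n_J)\ge n_J$ contribute to the first term. Since $\varrho_J=\exp(-\varepsilon^{-N-1})$ and the data are Gevrey,
$$\sup_{[0,T]}\|\mathfrak e\|_\sigma+\|u_0-U(0)\|_\sigma\le\exp(-\tfrac12\varepsilon^{-N-1}).\tag{8.1}$$

**Bounds for the Hessian.** Let $\sigma_0\ge6$ and let $\|u\|_{\sigma_0}$ be small. For $\frac32-\sigma_0\le\alpha\le\sigma_0$,

$$
\|F''(u)y\|_{\alpha-3/2}\le C\|u\|_{\sigma_0}\|y\|_\alpha,\qquad\|(dF''(u)\dot u)y\|_{\alpha-3/2}\le C\|\dot u\|_{\sigma_0}\|y\|_\alpha.\tag{8.2}
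$$

Indeed, Lemma 1 gives the case $\alpha=\sigma_0$. Symmetry of the Hessian and duality give $\alpha=\frac32-\sigma_0$. Interpolation gives the rest.

**Stability.** For $n\ge L$, let $u\in E_n$ solve the Galerkin equation
$$u_t=X_n(u):=-i\Pi_{\le n}\nabla H(u),\qquad u(0)=\Pi_{\le n}u_0.$$
Note that $U_t=X_n(U)+\Pi_{\le n}\mathfrak e$. We work on an interval where $\|u-U\|_\sigma\le\varepsilon$. All constants below are independent of $n$.

Put
$$\mathcal A(u)=dX_n(u),\qquad W=X_n(u)-X_n(U),\qquad Y=\mathcal A(u)^kW.$$
By (8.2) and the ellipticity of $\Lambda$,
$$\mathsf E:=\langle H''(u)Y,Y\rangle\simeq\|Y\|_{3/4}^2\simeq\|W\|_{\sigma-3/2}^2\simeq\|u-U\|_\sigma^2.$$

Differentiating $W$ gives
$$W_t=\mathcal A(u)W+\big(\mathcal A(u)-\mathcal A(U)\big)X_n(U)-\mathcal A(U)\Pi_{\le n}\mathfrak e.$$
Since $\|X_n(U)\|_\sigma\le1$, the last two terms are $O(\mathsf E^{1/2}+\|\mathfrak e\|_\sigma)$ in $H^{\sigma-3/2}$.

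Also $\|u_t\|_{\sigma-3/2}\le1$. So by (8.2), $\partial_t\mathcal A(u)$ is bounded $H^\alpha\to H^{\alpha-3/2}$ for $\frac34\le\alpha\le\sigma-\frac32$. Therefore
$$\|Y_t-\mathcal A(u)Y\|_{3/4}\le C(\mathsf E^{1/2}+\|\mathfrak e\|_\sigma).$$

Because $\mathcal A(u)=-i\Pi_{\le n}H''(u)$, we have $\langle H''(u)Y,\mathcal A(u)Y\rangle=0$. Using (8.2) once more for $\partial_tH''(u)$, we get
$$|\mathsf E_t|\le C\mathsf E+C\|\mathfrak e\|_\sigma\mathsf E^{1/2}.$$
Gronwall's inequality and (8.1) give
$$\|u(t)-U(t)\|_\sigma\le\exp\big(C\varepsilon^{-N}-\tfrac12\varepsilon^{-N-1}\big).\tag{8.3}$$
This improves the assumption $\|u-U\|_\sigma\le\varepsilon$. So every Galerkin solution exists on $[0,T]$ and satisfies (8.3).

**Existence.** The Galerkin solutions are bounded in $H^\sigma$ and uniformly Lipschitz in time with values in $H^{\sigma-3/2}$. A subsequence converges in $C([0,T];H^{s+1/4})$ to a solution of (2.1) with data $u_0$. The limit satisfies (8.3). Together with (6.2) and $K^C=\varepsilon^{-o(1)}$, this gives both bounds in the theorem. In (D), §2.1 shows that the limit solves the original system.

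**Uniqueness.** Let $u_1,u_2$ be two small solutions in $C([0,T'];H^{s+1/4})$. Their difference $w$ satisfies $w_t=-i\bar Hw$, where $\bar H=\int_0^1H''(u_2+\tau w)\,d\tau$. By (8.2) with $\sigma_0=6$,
$$\frac d{dt}\langle\bar Hw,w\rangle=\langle\bar H_tw,w\rangle\le C\|w\|_{3/4}^2\le C\langle\bar Hw,w\rangle.$$
So $w(0)=0$ implies $w=0$. By continuity in time, any solution with data $u_0$ coincides with the one constructed. This completes the proof. ∎

## References

1. P. Baldi, V. Julin, D. A. La Manna, *Liquid drop with capillarity and rotating traveling waves*, Arch. Ration. Mech. Anal. 250 (2026); arXiv:2408.02333.
2. D. Bambusi, J. Bernier, B. Grébert, R. Imekraz, *Almost global existence for Hamiltonian PDEs on compact manifolds*, arXiv:2502.17969.
3. D. Bambusi, B. Grébert, A. Maspero, D. Robert, *Growth of Sobolev norms for abstract linear Schrödinger equations*, arXiv:1706.09708.
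4. D. Bambusi, B. Langella, R. Montalto, *Growth of Sobolev norms for unbounded perturbations of the Schrödinger equation on flat tori*, arXiv:2012.02654.
5. J. Bernier, E. Faou, B. Grébert, *Long time behavior of the solutions of NLW on the d-dimensional torus*, arXiv:1906.05107.
6. M. Berti, J.-M. Delort, *Almost global existence of solutions for capillarity-gravity water waves equations with periodic spatial boundary conditions*, arXiv:1702.04674.
7. M. Berti, A. Maspero, F. Murgante, *Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence*, arXiv:2212.12255.
8. K. Beyer, M. Günther, *On the Cauchy problem for a capillary drop. Part I: irrotational motion*, Math. Methods Appl. Sci. 21 (1998).
9. R. Coifman, Y. Meyer, *Au delà des opérateurs pseudo-différentiels*, Astérisque 57 (1978).
10. J.-M. Delort, *Quasi-linear perturbations of Hamiltonian Klein–Gordon equations on spheres*, Mem. Amer. Math. Soc. 234 (2015).
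11. R. Feola, R. Montalto, F. Murgante, *Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves*, arXiv:2604.20968.
12. A. D. Ionescu, F. Pusateri, *Long-time existence for multi-dimensional periodic water waves*, Geom. Funct. Anal. 29 (2019); arXiv:1807.02932.
13. E. Kartashova, *Nonlinear resonances of water waves*, arXiv:0905.0050.
14. D. Lannes, *The Water Waves Problem*, American Mathematical Society, 2013.
15. C. Shao, *Longtime dynamics of irrotational spherical water drops: initial notes*, arXiv:2301.00115.
16. C. Shao, *On the Cauchy problem of spherical capillary water waves*, arXiv:2310.07113.
17. M. E. Taylor, *Pseudodifferential Operators*, Princeton University Press, 1981.
18. M. E. Taylor, *Beals–Cordes-type characterizations of pseudodifferential operators*, Proc. Amer. Math. Soc. 125 (1997).
19. A. Weinstein, *Asymptotics of eigenvalue clusters for the Laplacian plus a potential*, Duke Math. J. 44 (1977).
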